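\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\renewcommand{\labelenumi}{(\roman{enumi})}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\mm}{\mathfrak m}
\newcommand{\ep}{\varepsilon}
\newcommand{\pD}{{}^{p}D}

\begin{document}
\title{The Manin--Peyre formula for conic bundles over function fields and an application to weak approximation}
\author{Claude}
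\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The circle method counts curves on a hypersurface whose dimension is large compared to its degree. We obtain such a count for conic bundles, with no relation between dimension and degree. For a standard conic bundle over $\PP^n$, defined over the function field of any curve over a large finite field of odd characteristic, we prove the Manin--Peyre formula in an open cone of curve classes, with equidistribution and a power saving. If the discriminant is singular, curves that are highly tangent to it are left out of the count. The main step is a vanishing theorem for the cohomology of local systems on spaces of maps to $\PP^n$, which we prove by restricting to maps with many base points. As a corollary, these varieties satisfy the Hasse principle, weak approximation, and the lower bound in Manin's conjecture.
\end{abstract}

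\tableofcontents

\section{Introduction}

Let $C$ be a smooth projective geometrically connected curve of genus $g$ over $\F_q$, with function field $K$, and let $X$ be a smooth projective rationally connected variety over $K$. A point of $X(K)$ is a section of a model of $X$ over $C$. The conjectures of Batyrev, Manin, and Peyre predict that the number of sections in a sufficiently positive curve class, of anticanonical degree $h$, is asymptotic to $q^h$ times a Tamagawa number. See \cite{Pey} for this formulation with ``all the heights,'' and \cite{LT} for a survey.

For hypersurfaces the main tool is the circle method. Browning and Vishe \cite{BV} applied it to spaces of rational curves, and Hase-Liu \cite{HL1} extended it to curves of any genus. These results need exponentially many variables in terms of the degree, a requirement that Hase-Liu has recently lowered to a quadratic one over $\F_q(t)$ with $q$ large \cite{HL2}. In small dimension, the known cases are concentrated on varieties with a large group action and on certain rational varieties, such as the split quartic del Pezzo surfaces treated by Das, Lehmann, Tanimoto, and Tosteson \cite{DLTT} (see also \cite{Tan}). In this paper we treat conic bundles, in every dimension at least three and with a discriminant of any degree.

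\begin{defn}
Let $n\ge2$, and work over a field of characteristic different from $2$. Let $Q$ be a quadratic form on a rank three bundle $\mathcal E$ on $\PP^n$, with values in a line bundle and non-zero on every fiber. Let $X\subset\PP(\mathcal E)$ be its zero locus and $\Delta\subset\PP^n$ its discriminant. We call $f\colon X\to\PP^n$ a \emph{standard conic bundle} if $X$ is smooth, $\Delta$ is non-empty, and the preimage of each geometric component of $\Delta$ is irreducible. We write $d=\deg\Delta$.
\end{defn}

Such an $X$ has Picard number two, so a point $x\in X(K)$ has two heights. The first is the degree $e(x)$ of the map $f(x)\colon C\to\PP^n$. For the second, fix an adelic metric on $\omega_X^{-1}$ with values in $q_v^{\Z}$ at each place $v$, where $q_v=q^{\deg v}$. Let $q^{h(x)}$ be the resulting height and $\tau_v$ the resulting measure on $X(K_v)$. Let $\Omega=\prod_v\Omega_v$, where $\Omega_v\subset X(K_v)$ is compact and open, and equal to $X(K_v)$ for almost all $v$. Its \emph{Tamagawa measure} is
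\[
\tau(\Omega)=\left(\frac{q^{1-g}\,\#\Pic^0(C)}{q-1}\right)^{2}q^{(n+1)(1-g)}\prod_v\left(1-q_v^{-1}\right)^2\tau_v(\Omega_v).
\]
Put
\[
N(e,h,\Omega)=\#\{x\in X(K)\cap\Omega: f(x)\notin\Delta,\ e(x)=e,\ h(x)=h\}.
\]
The graph of $f(x)$ meets the closure of $\Delta$ in $\PP^n\times C$ along a divisor $\sum m_vv$. Let $N^\flat(e,h,\Omega)$ count only those $x$ for which
\[
\sum_{m_v\ge2}m_v\deg v\le\ep e,\qquad\text{where }\ep=\frac1{500d}.
\]
Our main result is the following.

\begin{thm}\label{thm:main}
Fix a family of standard conic bundles over a scheme $\mathcal B$ of finite type over $\Z[1/2]$. There is a $q_0$ with the following property. Let $q\ge q_0$, let $C$ be any curve over $\F_q$ as above, and let $X$ be the fiber over any $K$-point of $\mathcal B$. Then there are $\kappa,\delta>0$ such that, for every $\Omega$,
\[
N^\flat(e,h,\Omega)=\tau(\Omega)\,q^h+O\left(q^{h-\delta e}\right)\qquad\text{for all }e\ge1\text{ and }h\ge\kappa e.
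\]
If $\Delta$ is smooth, the same formula holds for $N(e,h,\Omega)$.
\end{thm}

\begin{rem}
One can take for $\mathcal B$ the space of standard conic bundles given by symmetric $3\times3$ matrices of forms of fixed degrees. Then $q_0$ depends only on $n$ and those degrees. It does not depend on $C$, on the heights of the coefficients, or on the bad reduction of $X$. Every odd characteristic is allowed, and so are prime fields.

For instance, a general hypersurface of bidegree $(a,2)$ in $\PP^2\times\PP^2$ is a standard conic bundle with smooth discriminant of degree $3a$. For $a=2$ these are the Verra threefolds, which are Fano. Over $\mathbb C$, very general conic bundles over $\PP^2$ with discriminant of large degree are not stably rational \cite{HKT}, and it is not known whether they are unirational.
\end{rem}

\begin{rem}
The theorem falls short of the full conjecture in two ways besides the size of $q$. It says nothing about classes with $h<\kappa e$. For singular $\Delta$ it gives only a lower bound for $N$: the fibers omitted from $N^\flat$ form an exponentially small proportion of all fibers (Lemma \ref{lem:squares}), but we do not bound the number of points on them.
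\end{rem}

Since $\Omega$ is arbitrary, the theorem has the following consequences.

\begin{cor}\label{cor:wa}
Let $q$ and $X$ be as in Theorem \ref{thm:main}.
\begin{enumerate}
\item The set $X(K)$ is dense in $\prod_vX(K_v)$.
\item If $X$ has points everywhere locally, then each dense Zariski open subset of $X$ contains $\gg hq^h$ rational points of anticanonical height $q^h$, for all large $h$.
\item If $X$ comes from a variety $X_0$ over $\F_q$, then every morphism from a finite subscheme of $C$ to $X_0$ extends to a morphism $C\to X_0$.
\end{enumerate}
\end{cor}

Part (ii) is the order of growth $B\log B$ in Manin's conjecture. Koll\'ar and Szab\'o \cite{KS} proved a statement like (iii), with $C=\PP^1$, for all separably rationally connected varieties, but their bound on $q$ grows with the length of the subscheme. Over number fields, the usual route to (i) for conic bundles of large degree assumes Schinzel's hypothesis (see \cite{HWW}).

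Let us describe the proof. We count points one conic at a time, as in the work of Batyrev and Tschinkel \cite{BT} and of Frei, Loughran, and Sofos \cite{FLS}. Let $F$ be the equation of $\Delta$. The components of the singular fibers define a quadratic character $\chi$ on $\Delta$. Up to small corrections, the number of points on the conic above $y\in\PP^n(K)$ is proportional to the divisor sum
\[
\sum_{Z\le\operatorname{div}F(y)}\chi(y|_Z).
\]
When $Z$ has small degree, its average over $y$ is computed by Riemann--Roch. When the complement of $Z$ has small degree, reciprocity gives the same answer. These two ranges play the role of the major arcs. The difficulty, familiar from Hooley's work on divisor sums, lies in the range between them, where the modulus $Z$ can be far larger than the number of available $y$.

We treat this range in the manner of Ellenberg, Venkatesh, and Westerland \cite{EVW}, by showing that a local system on the space of $y$'s has no cohomology in a range of degrees linear in $e$. The use of such local systems to encode divisor sums follows Sawin \cite{Saw}. To prove the vanishing, we compactify the space of maps by allowing base points. Near a base point $c$, many zeros of $F(y)$ collide, and their local monodromy turns out to be very large. As a result, if $c$ lies on both $Z$ and its complement, then the character $\chi(y|_Z)$ has no local invariants. With $r$ such base points, the K\"unneth formula puts all the local cohomology in degrees at least $r$. Imposing these base points takes only $O(r)$ ample conditions, so the weak Lefschetz theorem turns this local vanishing into a global one.

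We end with an example showing that the hypothesis on $h$ cannot simply be deleted.

\begin{example}
Let $X_0\subset\PP^2\times\PP^2$ be a Verra threefold over $\F_q$ with smooth discriminant. Suppose it contains a curve $\Gamma\times\{u\}$ with $\Gamma$ a line. These curves are the components of the singular fibers of the second projection, so one exists after enlarging $\F_q$. Since $\omega_{X_0}^{-1}=\OO(1,1)$, the degree $e$ maps $C\to\Gamma\times\{u\}$ give $\gg q^{2e}$ points with $h=e$. The formula of Theorem \ref{thm:main} would predict $O(q^e)$.
\end{example}

\section{Setting up the discriminant cover}

Fix $X$ as in Theorem \ref{thm:main}, and let $k=\overline{\F}_q$. Cohomology is taken over $k$, with coefficients in $\overline{\mathbb Q}_\ell$ for a prime $\ell\nmid q$. We assume throughout that $e$ is large. Implied constants may depend on $C$, $X$, the metric, and $\Omega$. The letter $\gamma$ denotes a constant depending \emph{only on the family over} $\mathcal B$. It may increase from line to line, and $\delta>0$ may decrease. We meet finitely many errors of the form $\gamma^eq^{-ce}$, where $c>0$ depends only on $n$ and $d$, and we choose $q_0$ so that each of them is $O(q^{-\delta e})$.

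We start with the local structure of $\Delta$, which for $n=2$ goes back to Beauville \cite{Bea}.

\begin{lem}\label{lem:structure}
Over $\overline K$, the following hold.
\begin{enumerate}
\item The divisor $\Delta$ is reduced, and it is smooth exactly where $Q$ has rank two. The components of the fibers form an \'etale double cover $B\to\Delta^{\mathrm{sm}}$, which is irreducible over each component of $\Delta$.
\item At a point lying on two components of $\Delta$, the form $Q$ is \'etale locally $\langle1,s,t\rangle$, where $s,t$ are part of a coordinate system. In particular, $B$ is given by $\sqrt{-t}$ on the branch $s=0$, and by $\sqrt{-s}$ on the branch $t=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Near a point of rank two we have $Q=\langle1,-1,s\rangle$, and the smoothness of $X$ gives $ds\ne0$. Near a point of rank one we have $Q=u_0^2+au_1^2+2bu_1u_2+cu_2^2$, where $a,b,c$ vanish at the point, so $\Delta$ is singular there. The smoothness of $X$ says that the derivatives of the binary form have no common zero. After a linear change of $u_1,u_2$, the differentials $da$ and $dc$ are therefore independent. So the rank one locus has codimension at least two, and (i) follows.

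At a point on two components, the rank one locus has codimension exactly two, which forces $b\in(a,c)$. The binary form is then $aQ_1+cQ_2$, where $Q_1$ and $Q_2$ have no common zero. Diagonalizing this pencil gives (ii).
\end{proof}

Note that $d\ge2$, since a hyperplane has no connected \'etale double cover.

Let $\widehat B$ be the pullback of $B$ to the punctured affine cone over $\Delta$. By Jouanolou's device, there is an affine variety $\mathcal A$ that is an affine space bundle over $\widehat B$. We can make this construction over each of finitely many strata of $\mathcal B$. Hence $\mathcal A$ is cut out by at most $\gamma$ equations $G_i(y,w)=0$ of degree at most $\gamma$, where $y$ is the point of the cone and $w$ has at most $\gamma$ coordinates.

\begin{notation}\label{nota:S}
Fix a non-empty finite set $S$ of places, and put $C^\circ=C\setminus S$. We take $S$ large enough that:
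\begin{enumerate}
\item $X$, $B$, and $\mathcal A$ spread out over $C^\circ$, each fiber being a standard conic bundle, and the geometric components of $\Delta$ are defined over an \'etale cover of $C^\circ$;
\item for $v\notin S$, the metric comes from this model and $\Omega_v=X(K_v)$;
\item $\Pic(C^\circ)=0$.
\end{enumerate}
Let $F$ be the equation of the closure of $\Delta$ in $\PP^n\times C$. For a line bundle $L$ and $y\in H^0(C,L)^{n+1}$, write $D(y)=\sum m_v(y)v$ for the divisor of zeros of $F(y)$. It has degree $d\deg L+O(1)$. If $F(y)=0$, we regard every divisor as contained in $D(y)$.
\end{notation}

If $z\in C^\circ$ is a simple point of $D(y)$, then $y(z)$ is non-zero and defines a point of $\Delta^{\mathrm{sm}}$. Indeed, $F$ vanishes doubly at the origin and along the rank one locus.

\begin{notation}\label{nota:class}
A \emph{congruence class} consists of a line bundle $L$ of degree $e$, an effective divisor $\mm$ of degree at most $e/(100d)$ whose support $T$ contains $S$, and a primitive vector $j\in H^0(\mm,L)^{n+1}$. We require that, for each $v\in T$, the order of vanishing $m_v(j)$ of $F(j)$ be less than the multiplicity of $\mm$ at $v$. Put
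\[
W=H^0(C,L)^{n+1},\qquad A=\{y\in W:y\equiv j\bmod\mm\}.
\]
Then $A$ is an affine space of dimension $\nu=(n+1)(e+1-g-\deg\mm)$. For $y\in A$, the divisor
\[
D'(y)=D(y)-\sum_{v\in T}m_v(j)v
\]
is effective and disjoint from $T$. Call its degree $e'$.

Let $U\subset A$ be the open set where $D'(y)$ is reduced. Let $\pi\colon J\to U$ be the \'etale cover of degree $2^{e'}$ that parametrizes a lift of $y(z)$ to $B$ for every geometric point $z$ of $D'(y)$.
\end{notation}

Write $\chi_z$ for the line of odd functions on the two lifts of $y(z)$, and put $\chi_Z=\bigotimes_{z\in Z}\chi_z$. Then
\[
\pi_*\overline{\mathbb Q}_\ell=\bigoplus_{a=0}^{e'}\mathcal F_a,\qquad(\mathcal F_a)_y=\bigoplus_{Z\le D'(y),\ \deg Z=a}\chi_Z.
\]
Each $\mathcal F_a$ is a self-dual local system. All our estimates will be uniform in the congruence class.

\begin{lem}\label{lem:codim}
Let $L'$ be a line bundle of degree at least $e/2$, and let $b\le\lceil e/8\rceil$. Each of the following subsets of $H^0(C_k,L')^{n+1}$ has codimension at least $b/d$:
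\begin{enumerate}
\item the set of $y$ with $Z\le D(y)$, for a given effective divisor $Z$ of degree $b$;
\item the set of $y$ with $2Z\le D(y)$ for some effective divisor $Z$ of degree $b$.
\end{enumerate}
\end{lem}

\begin{proof}
By Riemann--Roch, restriction to $2Z$ is surjective, so we can work with jets at one point. Let $\varpi$ be a local parameter. After a linear change of variables, $F$ is a unit times a monic polynomial of degree $d$ in $y_0$. Fix the other coordinates. If $F(y)\equiv0\bmod\varpi^m$, then $y_0$ differs from one of the $d$ roots by an element of valuation at least $m/d$. This leaves finitely many choices for $y_0\bmod\varpi^{\lceil m/d\rceil}$. So the condition has codimension at least $m/d$, which gives (i).

At a point of $C^\circ$, the condition $F(y)\equiv0\bmod\varpi^2$ has codimension at least two, because the fiber of $\Delta$ is reduced. A point of multiplicity $m$ in $Z$ that moves in $C^\circ$ therefore imposes at least $\max(2,2m/d)-1\ge m/d$ conditions. The points above $S$ do not move. This gives (ii).
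\end{proof}

\section{Monodromy near a base point}

In this section we work over $k$. Let $y_0\in W$ satisfy $F(y_0)\ne0$, and suppose all its coordinates vanish to order at least two at a point $c\in C^\circ$. Let $R$ be the strict henselization of $W$ at $y_0$, and let $G$ be the absolute Galois group of the fraction field of $R$.

For the generic $y$, the divisor $D(y)$ is reduced by Lemma \ref{lem:codim}. Let $\mathcal R$ be the set of its points that specialize to $c$. Then $G$ acts on $\mathcal R$ and on the $2\,\#\mathcal R$ lifts of these points to $B$. An element of $G$ fixing $z\in\mathcal R$ is said to \emph{flip} $z$ if it exchanges the two lifts of $z$.

\begin{prop}\label{prop:monodromy}
For every non-empty proper subset $Z\subset\mathcal R$, some element of $G$ fixes $\mathcal R$ pointwise and acts by $-1$ on $\chi_Z$.
\end{prop}

\begin{proof}
Choose a connected affine \'etale neighborhood $C'$ of $c$ over which the geometric components $\Delta_i$ of $\Delta$ are defined. Accordingly $\mathcal R=\bigsqcup\mathcal R_i$, and each $\mathcal R_i$ has at least two elements. We make three claims.

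\emph{(a) The group $G$ is transitive on ordered pairs of lifts of distinct elements of $\mathcal R_i$.}

Let $\mathcal J\to C'\times C'$ be the vector bundle with fiber $H^0(z_1+z_2,L)^{n+1}$. Its generic fiber is the product of the fibers of $L^{n+1}$ at $z_1$ and $z_2$. It receives a map from the product of the two corresponding copies of $\widehat B|_{\Delta_i}$, and this product is geometrically integral by Lemma \ref{lem:structure}. Let $\mathcal J'$ be the normalization of the closure of its image in the function field of the product.

The finite map $\mathcal J'\to\mathcal J$ is equivariant for scaling, so the coordinate ring of $\mathcal J'$ is graded by the non-negative integers. Its degree zero part is integral over $\OO(C'\times C')$. Since the generic fiber is geometrically integral, that part equals $\OO(C'\times C')$. The points of $\mathcal J'$ above the zero section are fixed by scaling. Hence exactly one of them lies above each point of the zero section.

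Pull $\mathcal J'$ back along the smooth map $W\times C'\times C'\to\mathcal J$. The result is normal. It has exactly one point above $(y_0,c,c)$, because $y_0\equiv0\bmod2c$. Its strict henselization at this point is therefore a domain, and it is finite over $R$ because $F(y_0)\ne0$. Its geometric generic fiber is the set of pairs in (a). This proves the claim.

\emph{(b) Some element of $G$ transposes two elements of $\mathcal R_i$ and fixes the lifts of all other elements of $\mathcal R$.}

Consider the pairs $(y,z)$ such that $y(z)\in\Delta_i\cap\Delta^{\mathrm{sm}}$ and $2z\le D(y)$. This is a condition of codimension two on $y\bmod2z$, invariant under scaling. So the closure of this locus contains $(y_0,c)$, and it gives a divisor in $\operatorname{Spec}R$. At a generic point of this divisor, $D(y)$ has one double point and no other multiple point, since jets at different points are independent. The variety $\{(y,z):z\in D(y)\}$ is smooth at the double point. So inertia exchanges the two zeros that collide there, and it acts trivially on the lifts of the others.

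\emph{(c) If $i\ne i'$, some element of $G$ fixes $\mathcal R$ pointwise and flips exactly two elements, one in $\mathcal R_i$ and one in $\mathcal R_{i'}$.}

Argue as in (b), using the pairs with $y(z)\in\Delta_i\cap\Delta_{i'}$. At a generic point of the resulting divisor, $y$ is transverse to the two branches $s=0$ and $t=0$ of Lemma \ref{lem:structure}. So inertia fixes the zero $z_1$ of $s(y)$ and the zero $z_2$ of $t(y)$. Both $t(y(z_1))$ and $s(y(z_2))$ are uniformizers along the divisor, so inertia flips $z_1$ and $z_2$ together.

We now combine the claims. By (a) and (b), every transposition in every $\mathcal R_i$ is induced by an element that fixes all the other lifts. Take distinct $z_1,z_2\in\mathcal R_i$. By (a), some $\sigma\in G$ fixes both, and flips $z_1$ but not $z_2$. After multiplying by transpositions that do not involve $z_1$ or $z_2$, we may assume $\sigma$ fixes $\mathcal R$ pointwise. Its commutator with an element inducing the transposition $(z_1\,z_2)$ flips exactly $z_1$ and $z_2$. Together with (c), this shows that any two elements of $\mathcal R$ can be flipped with all the others left alone. Take one in $Z$ and one outside.
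\end{proof}

\section{Vanishing of cohomology}

We keep Notation \ref{nota:class}, and put
\[
r=\left\lfloor\frac{e}{50(n+3)d}\right\rfloor.
\]
The goal of this section is the following statement, which takes the place of a minor arc estimate.

\begin{prop}\label{prop:vanishing}
If $\min(a,e'-a)\ge e/8$, then $H^i(U,\mathcal F_a)=0$ for all $i<r$.
\end{prop}

We use the weak Lefschetz theorem in the following form, where $\pD^{\ge m}$ refers to the middle perversity.

\begin{lem}\label{lem:artin}
Let $Y$ be a projective scheme over $k$, and let $\mathcal K\in\pD^{\ge m}(Y)$. Let $Y'\subset Y$ be the common zero locus of $t$ sections of ample line bundles. Then $\mathcal K|_{Y'}\in\pD^{\ge m-t}$, and $H^i(Y,\mathcal K)\to H^i(Y',\mathcal K)$ is injective for $i\le m-t$.
\end{lem}

\begin{proof}
By induction we may take $t=1$. Then $Y\setminus Y'$ is affine, so its compactly supported cohomology with coefficients in $\mathcal K$ vanishes below degree $m$, by Artin's theorem. Moreover, restriction to $Y'$ has perverse amplitude $[-1,0]$. See \cite[\S4.1]{BBD}.
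\end{proof}

Let $V\subset W$ be the space of $y$ with $y\equiv\lambda j\bmod\mm$ for some scalar $\lambda$. Then $P=\PP(V)$ is the projective closure of $A$. Choose distinct points $c_1,\dots,c_r\in C(k)$ outside $T$, and let $\Sigma$ be the reduced divisor $T+\sum c_t$. Define the closed subset
\[
\mathcal N=\{y\in P: 2Z\le D(y)+\Sigma\text{ for some effective }Z\text{ of degree }\lceil e/8\rceil\}.
\]
It contains the locus $F(y)=0$.

\begin{lem}\label{lem:bad}
The set $\mathcal N$ has codimension at least $e/(10d)$ in $P$. So does $\{y\in P:Z\le D(y)\}$, for any effective $Z$ of degree at least $e/8$.
\end{lem}

\begin{proof}
Both sets are closed, so it is enough to bound the codimension of their intersections with the hyperplane $\lambda=0$. On this hyperplane $y$ comes from a vector $y'\in H^0(C,L(-\mm))^{n+1}$, and $D(y)=D(y')+d\mm$. Removing from $Z$ its common part with $d\mm+\Sigma$ leaves a divisor of degree at least $e/8-(d+1)\deg\mm-r\ge e/10$. Now apply Lemma \ref{lem:codim} to $y'$.
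\end{proof}

The formula for $D'(y)$ defines an effective divisor for every $y\in P\setminus\mathcal N$. Let
\[
\overline I=\{(y,Z,Z')\in(P\setminus\mathcal N)\times\Sym^aC\times\Sym^{e'-a}C: Z+Z'=D'(y)\},
\]
which is finite over $P\setminus\mathcal N$. Let $u\colon I\to\overline I$ be the inclusion of the preimage of $U$. The lines $\chi_Z$ form a local system $\chi$ on $I$, whose pushforward to $U$ is $\mathcal F_a$. Put $\mathcal G=Ru_*\chi$. Finally, let $\Lambda\subset\overline I$ be the closed subset on which
\begin{equation}\label{eq:Lambda}
y\equiv0\bmod2c_t,\qquad c_t\in Z,\qquad c_t\in Z'\qquad(1\le t\le r).
\end{equation}

\begin{lem}\label{lem:stalks}
The stalks of $\mathcal G$ along $\Lambda$ are concentrated in degrees at least $r$.
\end{lem}

\begin{proof}
We show that $\overline I$ is locally a product, by a device similar to Drinfeld's finite-dimensional models for arc spaces \cite{Dri}.

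Replace $P$ by $V\setminus0$, and fix a point $\xi\in\Lambda$ above $y_0$. Call a point of $C_k$ \emph{special} if it lies in $\Sigma$ or is a multiple point of $D(y_0)$. Since $y_0\notin\mathcal N$, the multiplicities of $D(y_0)$ at the special points add up to less than $3\lceil e/8\rceil\le e/2$.

On an \'etale neighborhood of $\xi$ we can write $Z=Z_0+\dots+Z_r+Z_\infty$, and likewise for $Z'$. Here $Z_t$ specializes to a multiple of $c_t$ for $1\le t\le r$, the divisor $Z_0$ specializes to one supported on the other special points, and $Z_\infty$ is the rest. Put $D_t=Z_t+Z_t'$.

For $1\le t\le r$, let $Y_t$ be the scheme of triples $(Z_t,Z_t',\bar y)$ with $\bar y\in H^0(D_t,L)^{n+1}$ and $F(\bar y)=0$. Let $Y_0$ be the scheme of tuples $(Z_0,Z_0',\lambda,\bar y)$, where $\bar y\in H^0(D_0+\mm,L)^{n+1}$ is congruent to $\lambda j$ modulo $\mm$, and $F(\bar y)$ vanishes on $D_0+\sum m_v(j)v$. Restricting $y$ gives a map from our neighborhood to $Y_0\times\dots\times Y_r$.

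This map is smooth at $\xi$. Indeed, forgetting $Z_\infty$ and $Z_\infty'$ is \'etale, since their sum is reduced. What remains is an affine space bundle by Riemann--Roch, since $\deg(D_0+\dots+D_r+\mm)\le e-2g+1$.

Let $Y_t^\circ\subset Y_t$ be the open set where $D_t$ is reduced, avoids $T$, and is mapped by $\bar y$ into $\Delta^{\mathrm{sm}}$. For $t=0$ we also require $\lambda\ne0$. Near $\xi$, the open set $I$ is the preimage of $\prod Y_t^\circ$. The local system $\chi$ is the pullback of the external product of the $\chi_{Z_t}$, tensored with $\chi_{Z_\infty}$, which is lisse at $\xi$. By smooth base change and the K\"unneth formula \cite[4.2.7]{BBD},
\[
\mathcal G_\xi\cong\mathcal G_0\otimes\mathcal G_1\otimes\dots\otimes\mathcal G_r,
\]
where $\mathcal G_t$ is the stalk of the derived direct image of $\chi_{Z_t}$ from $Y_t^\circ$ to $Y_t$. Each $\mathcal G_t$ lies in non-negative degrees. So it suffices to show that $H^0(\mathcal G_t)=0$ for $t\ge1$.

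We may compute $\mathcal G_t$ on the scheme $\{(y,Z_t,Z_t'):y\in W,\ Z_t+Z_t'\le D(y)\}$, which is smooth over $Y_t$. Its strict henselization is finite over the ring $R$ of the previous section, taken with $c=c_t$. The preimage of $Y_t^\circ$ is \'etale over $R$, and its geometric generic fiber is the set of subsets of $\mathcal R$ of size $\deg Z_t$. By \eqref{eq:Lambda}, these subsets are non-empty and proper. Proposition \ref{prop:monodromy} now shows that $\chi_{Z_t}$ is non-trivial on every connected component. Hence $H^0(\mathcal G_t)=0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:vanishing}]
Let $\varphi\colon\overline I\to P$ be the projection. Direct image under a quasi-finite map preserves $\pD^{\ge\nu}$, and $I$ is smooth of dimension $\nu$. So $\mathcal G$ and $R\varphi_*\mathcal G$ lie in $\pD^{\ge\nu}$. We also have $H^i(U,\mathcal F_a)=H^i(P,R\varphi_*\mathcal G)$.

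Let $Y\subset P$ be a general complete intersection of hypersurfaces of large degree, of dimension $m=\lceil e/(10d)\rceil-1$. By Lemma \ref{lem:bad}, it avoids $\mathcal N$. The sets $\{y:Z\le D(y)\}$, for $Z$ of degree $a$ or $e'-a$, form a bounded family, and they have codimension greater than $m$. A general hypersurface of large degree contains no positive-dimensional component of any member of a bounded family, because containing a given curve imposes more conditions than the degree. Hence $Y$ meets each of these sets in finitely many points.

It follows that $\overline I_Y=\varphi^{-1}(Y)$ is projective, and finite over each of $P$, $\Sym^aC$, and $\Sym^{e'-a}C$. By Lemma \ref{lem:artin} and proper base change, we have $\mathcal G|_{\overline I_Y}\in\pD^{\ge m}$, and the map $H^i(U,\mathcal F_a)\to H^i(\overline I_Y,\mathcal G)$ is injective for $i\le m$.

The divisors containing a given point form an ample divisor on a symmetric power of $C$. So the conditions \eqref{eq:Lambda} amount to the vanishing of $(2n+4)r$ sections of ample line bundles on $\overline I_Y$. Since $(2n+5)r\le m$, a second application of Lemma \ref{lem:artin} shows that
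\[
H^i(U,\mathcal F_a)\longrightarrow H^i(\Lambda\cap\overline I_Y,\mathcal G)
\]
is injective for $i<r$. The target is zero in these degrees by Lemma \ref{lem:stalks}.
\end{proof}

\section{Counting points on $J$}

To turn Proposition \ref{prop:vanishing} into a point count, we need a bound for Betti numbers whose exponential rate does not depend on $C$ or on the coefficients of $X$. We use Theorem 12 of Katz \cite{Katz}: if a closed subscheme of $\mathbb A^s$ is defined by $t$ equations of degree at most $b$, then its compactly supported Betti numbers add up to at most $3(b+2)^{s+t}$.

\begin{lem}\label{lem:betti}
We have $\sum_i\dim H^i_c(J,\overline{\mathbb Q}_\ell)\ll\gamma^e$.
\end{lem}

\begin{proof}
Fix $v_0\in S$. Since $\Pic(C^\circ)=0$, there is a nowhere vanishing vector field $\partial$ on $C^\circ$. For the same reason, $L$ is the line bundle of a multiple of $v_0$ plus one of finitely many divisors supported on $S$. So we may regard the coordinates of $y$ as functions on $C^\circ$. Dividing $F(y)$ by a fixed function, we obtain a section $F'(y)$ of a fixed line bundle $\OO(E_1)$ whose divisor of zeros is exactly $D'(y)$.

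Let $E_2$ be the least multiple of $v_0$ of degree at least $e'+2g$. Introduce unknowns $w_0$ and $w$ with all coordinates in $H^0(C,\OO(E_2))$, and consider the equations
\[
G_i(y,w)=F'(y)u_i,\qquad w_0\,\partial F(y)-1=F'(y)u_0,
\]
where $y\in A$. The left-hand sides lie in $H^0(C,\OO(E_3))$ for a fixed divisor $E_3$, supported on $S$ and of degree at most $\gamma e+O(1)$. We let the unknowns $u_i$ and $u_0$ range over $H^0(C,\OO(E_3-E_1))$. This is a system of at most $\gamma e+O(1)$ equations of degree at most $\gamma$, in at most $\gamma e+O(1)$ variables.

The last equation says that $D'(y)$ is reduced and determines $w_0$ on $D'(y)$. The others say that $(y,w)$ maps $D'(y)$ to $\mathcal A$. The unknowns $u_i$ and $u_0$ are determined by the rest. By Riemann--Roch, the solution set is therefore an iterated affine space bundle over $J$. Its compactly supported Betti numbers are those of $J$ up to a shift, and Katz's bound applies.
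\end{proof}

\begin{lem}\label{lem:squares}
The number of $y\in A(\F_q)$ such that $2Z\le D(y)$ for some effective $Z$ of degree at least $e/8$ is $\ll\gamma^eq^{\nu-e/(10d)}$. For $0<\beta\le1/8$, the number of $y\in W(\F_q)$ with $F(y)\neq0$ such that $2Z\le D(y)$ for some effective $Z$ of degree at least $\beta e$ is $\ll\gamma^eq^{(n+1)e-\beta e/d}$.
\end{lem}

\begin{proof}
We may take $Z$ maximal, and hence defined over $\F_q$. There are $O(e)$ choices for the line bundle $\OO(Z)$. For each of them, consider the variety of triples $(y,s,s')$ with $F(y)=s^2s'\ne0$, where $s$ is a section of $\OO(Z)$ and $s'$ is a section of the complementary line bundle. Its fibers over $y$ have dimension at most one, so its dimension is bounded by Lemma \ref{lem:bad} in the first case and by Lemma \ref{lem:codim} in the second. By B\'ezout's theorem, the degrees of its components add up to $O(\gamma^e)$. Finally, an affine variety of dimension $m$ and degree $b$ has at most $bq^m$ rational points.
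\end{proof}

\begin{notation}\label{nota:sigma}
Let $v\notin S$ and $y\in\OO_v^{n+1}$. If $y$ reduces to a point of $\Delta^{\mathrm{sm}}$, put $\chi_v(y)=\pm1$ according to whether this point lifts to $B$ over the residue field. Otherwise put $\chi_v(y)=0$. Using the Haar measure of total mass one, define
\[
\sigma_v=\int_{m_v(y)\le1}\left(1+\chi_v(y)\right)dy,\qquad\mathfrak S_T=\prod_{v\notin T}\sigma_v.
\]
\end{notation}

Since $B$ is geometrically irreducible over each geometric component of $\Delta$, the Lang--Weil bound gives
\begin{equation}\label{eq:LW}
\int\chi_v(y)\,dy\ll q_v^{-3/2}.
\end{equation}
The set where $m_v(y)\ge2$ has measure $O(q_v^{-2})$. In particular, $\mathfrak S_T$ converges absolutely and is bounded independently of $T$.

\begin{prop}\label{prop:count}
Suppose $J=J^+\sqcup J^-$ is a decomposition into open subschemes over $\F_q$, such that changing one lift moves a geometric point from one part to the other. Then
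\[
\#J^\pm(\F_q)=q^\nu\left(\mathfrak S_T+O(q^{-\delta e})\right).
\]
\end{prop}

\begin{proof}
Let $t_a$ be the alternating trace of Frobenius on $H_c^*(U,\mathcal F_a)$, so that $\#J(\F_q)=\sum_at_a$. Let $\iota$ be the function equal to $\pm1$ on $J^\pm$. It is a section of $\mathcal F_{e'}$, and multiplication by $\iota$ exchanges $\mathcal F_a$ and $\mathcal F_{e'-a}$. Hence $t_a=t_{e'-a}$. Moreover, $\#J^+(\F_q)-\#J^-(\F_q)$ is the trace of $\iota$ times Frobenius, and only $\mathcal F_{e'/2}$ can contribute to it.

If $\min(a,e'-a)\ge e/8$, then $H^i_c(U,\mathcal F_a)=0$ for $i>2\nu-r$, by Proposition \ref{prop:vanishing} and Poincar\'e duality. By Deligne's theorem \cite{Del} and Lemma \ref{lem:betti}, these values of $a$ contribute $O(\gamma^eq^{\nu-r/2})$ to either trace. Since $e'>e/4$, we obtain
\[
\#J^\pm(\F_q)=\sum_{a<e/8}t_a+O\left(q^{\nu-\delta e}\right).
\]

Now detect the condition $y\in U$ with the M\"obius function. This gives
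\[
\sum_{a<e/8}t_a=\sum_{y\in A(\F_q)}\ \sum_{2Z'\le D'(y)}\mu(Z')\sum_{\substack{Z\le D'(y)\\ \deg Z<e/8}}\ \prod_{v\in Z}\chi_v(y),
\]
where $Z$ and $Z'$ run over reduced divisors. Each $y$ has at most $4^{e'}$ terms. So the terms with $\deg Z'\ge e/8$ contribute $O(q^{\nu-\delta e})$, by Lemma \ref{lem:squares}.

For the remaining pairs $(Z,Z')$, the vector $y$ is equidistributed modulo $Z+2Z'$. They contribute $q^\nu$ times the sum of the coefficients of $s^at^b$, over $a,b<e/8$, in
\[
\prod_{v\notin T}\int\left(1+\chi_v(y)s^{\deg v}\right)\left(1-\mathbf 1_{m_v(y)\ge2}\,t^{\deg v}\right)dy.
\]
By \eqref{eq:LW}, the expansion of this product converges absolutely for $|s|,|t|\le q^{1/4}$, uniformly in $T$. Its value at $s=t=1$ is $\mathfrak S_T$. The truncated sum is therefore $\mathfrak S_T+O(q^{-e/32})$.
\end{proof}

\section{Points on a single conic}

Let $y\in\PP^n(K)\setminus\Delta$ have degree $e$, and let $X_y$ be the conic above it. Our metric on $\omega_X^{-1}$ and the standard metric on $\OO(1)$ induce a metric on $\omega_{X_y}^{-1}$. The corresponding logarithmic height is
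\[
s(x)=h(x)-(n+1)e.
\]
The same construction gives a metric and a measure $\tau_{y,v}$ on $X_y(K_v)$ for every local point $y\in\PP^n(K_v)\setminus\Delta$.

All sections of a ruled surface have self-intersections of the same parity, and we need to keep track of this. Suppose $X_y(K_v)\ne\emptyset$. The smooth models of $X_y$ over $\OO_v$ are the vertices of a tree whose edges are the elementary modifications. We say two of them have the same \emph{type} if their distance is even. For a smooth model $\mathcal Y$, write our metric as $q_v^{-\phi_{\mathcal Y}(x)}$ times the metric defined by $\mathcal Y$. An elementary modification changes $\phi_{\mathcal Y}(x)$ by $\pm1$. The \emph{type of a point} $x\in X_y(K_v)$ is the type of the models for which $\phi_{\mathcal Y}(x)$ is even.

\begin{notation}\label{nota:omega}
For a type $\theta$, put
\[
\omega_v(y,\theta)=\frac{\tau_{y,v}\{x\in X_y(K_v)\cap\Omega_v:x\text{ has type }\theta\}}{1+q_v^{-1}}.
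\]
If $X_y(K_v)=\emptyset$, there are no types, and sums over $\theta$ are empty.
\end{notation}

\begin{lem}\label{lem:local}
Let $y\in\OO_v^{n+1}$ be primitive with $F(y)\ne0$. Put $m=m_v(y)$, and let $\varpi$ be a uniformizer.
\begin{enumerate}
\item Let $v\notin S$. If $m=0$, then $\omega_v(y,\theta)$ is $1$ for the type of the given model and $0$ for the other type. If $m=1$, then $X_y(K_v)\ne\emptyset$ exactly when $\chi_v(y)=1$. In that case the two types correspond to the two components of the special fiber, and $\omega_v(y,\theta)=(1+q_v^{-1})^{-1}$ for both.
\item If $X_y(K_v)\ne\emptyset$, there is a smooth model $\mathcal Y$ such that $\phi_{\mathcal Y}\ll m+1$, and such that $\phi_{\mathcal Y}$ and the indicator function of $\Omega_v$ are constant on residue classes modulo $\varpi^{O(m+1)}$.
\item There are integers $n_v\ge1$ independent of $y$, equal to $1$ for $v\notin S$, with the following property. If $y'\equiv y\bmod\varpi^{m+n_v}$, then the matrix $(Q_y^{-1}Q_{y'})^{-1/2}$ defines an isomorphism $X_y\cong X_{y'}$ that respects the metrics and $\Omega_v$.
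\item If $\Delta$ is smooth and $S$ is large enough, then $\sum_\theta\omega_v(y,\theta)\le m+1$ for $v\notin S$, and this sum is $O(m+1)$ for $v\in S$.
\end{enumerate}
\end{lem}

\begin{proof}
For $v\notin S$, trivialize $\mathcal E$ near the reduction of $y$. Then $Q_y$ is an integral symmetric matrix whose determinant has valuation $m$. For $v\in S$, cover $\PP^n(K_v)$ by finitely many balls on which $\mathcal E$ is trivial and, after scaling, $Q$ is given by integral power series. The determinant then has valuation $m+O(1)$.

For (i), only the case $m=1$ needs comment. The given model is regular, so it has a point exactly when its two components are rational. It is then the blow-up of a smooth model at a point. The points reducing to either component have measure one, and $\phi_{\mathcal Y}$ differs by one between the two components.

For (ii), diagonalize $Q_y$. Scaling the form and the coordinates by powers $\varpi^{O(m+1)}$ makes the determinant have valuation at most one. At most one contraction then gives a smooth model. The change of coordinates and its inverse have entries of valuation at least $-O(m+1)$, and the claims follow.

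For (iii), we have $Q_y^{-1}Q_{y'}\equiv1\bmod\varpi$, so the inverse square root is defined by the binomial series. It is an isometry because $Q_y^{-1}Q_{y'}$ is self-adjoint for $Q_y$. For $v\notin S$ it identifies the two models. For $v\in S$ it is as close to the identity as we like once $n_v$ is large. This suffices, since the metric and $\Omega_v$ are locally constant on the compact space $X(K_v)$.

For (iv) and $v\notin S$, the special fiber of the minimal resolution is geometrically a chain of $m+1$ rational curves. The resolution is crepant, so $\tau_{y,v}(X_y(K_v))$ is the number of smooth rational points on this chain divided by $q_v$. For $v\in S$, the forms $Q_y$ all have rank at least two. By compactness, the same computation applies after a bounded change of coordinates.
\end{proof}

Now return to a global point $y$. Let $\theta=(\theta_v)$ be a collection of types, equal to that of the given model for almost all $v$. Smooth models of these types glue to a ruled surface $\PP(E)$ over $C$. The \emph{parity} $|\theta|=\deg E\bmod2$ depends only on $\theta$.

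\begin{lem}\label{lem:conic}
There is a constant $\kappa_0$ such that, for all $s\ge0$,
\[
\#\{x\in X_y(K)\cap\Omega:s(x)=s\}=c_K\,q^s\sum_{|\theta|\equiv s}\ \prod_v\omega_v(y,\theta_v)+O\left(q^{s/2+\kappa_0e}\right),
\]
where
\[
c_K=\frac{q^{2-2g}\,\#\Pic^0(C)}{q-1}\prod_v\left(1-q_v^{-2}\right).
\]
\end{lem}

\begin{proof}
By the Hasse principle for conics, we may assume $X_y\cong\PP^1_K$. Use the models of Lemma \ref{lem:local}(ii) at the places in $S$ and in $D(y)$, and the given model elsewhere. We obtain a ruled surface $\PP(E)$ and an effective divisor $\mathfrak n$ of degree $O(e)$ such that
\[
s(x)=s_E(x)+\sum_v\phi_v(x)\deg v.
\]
Here $s_E(x)$ is the self-intersection of the section $x$. The sum is $O(e)$, and both it and the condition $x\in\Omega$ depend only on $x\bmod\mathfrak n$.

A section is a line subbundle $M^{-1}\subset E$, and then $s_E=\deg(E\otimes M)$. Since $\omega_{X/\PP^n}^{-1}\otimes f^*\OO(b)$ is ample for some $b$, we have $s(x)\ge-O(e)$ for all $x\in X_y(K)$. Hence $s_E(x)\ge-O(e)$ as well. Writing $\sigma=\deg(E\otimes M)$, it follows that $H^0(E\otimes M)=0$ for $\sigma\le-O(e)$. By Serre duality, $H^1(E\otimes M)=0$ for $\sigma\ge O(e)$. In between, $h^0(E\otimes M)=O(e)$.

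Fix $\sigma\equiv\deg E\bmod2$ and a residue class modulo $\mathfrak n$. We count nowhere vanishing sections of $E\otimes M$ in this class by M\"obius inversion over their divisor of zeros $Z$, which is prime to $\mathfrak n$. Riemann--Roch gives the exact count when $\deg Z\le\sigma/2-O(e)$. The remaining terms, and the tail of the main term, contribute $O(q^{\sigma/2+O(e)})$. Summing over $M$ and dividing by $q-1$, we find that the class contains
\[
\frac{c_K\,q^\sigma}{\#\PP^1(\OO_{\mathfrak n})}+O\left(q^{\sigma/2+O(e)}\right)
\]
points with $s_E=\sigma$.

Now take $\sigma=s-\sum\phi_v\deg v$ and sum over the $q^{O(e)}$ residue classes. The measure $\tau_{y,v}$ is $q_v^{-\phi_v}$ times the uniform measure of mass $1+q_v^{-1}$. The condition $\sigma\equiv\deg E$ says that the types of the class have parity $s$. This gives the formula.
\end{proof}

\section{Putting everything together}

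Put $s=h-(n+1)e$, and choose $\kappa$ so that $h\ge\kappa e$ implies $s\ge2(\kappa_0+1)e$. There are $O(q^{(n+1)e})$ points $y$ of degree $e$. So Lemma \ref{lem:conic} gives
\begin{equation}\label{eq:fibers}
N^\flat(e,h,\Omega)=c_K\,q^s\,\Sigma^\flat+O\left(q^{h-e}\right),\qquad\Sigma^\flat=\sum_y\sum_{|\theta|\equiv s}\ \prod_v\omega_v(y,\theta_v).
\end{equation}
Here $y$ runs over the points of $\PP^n(K)\setminus\Delta$ of degree $e$ with $\sum_{m_v\ge2}m_v\deg v\le\ep e$. We view these as pairs consisting of $L\in\Pic^e(C)$ and a vector in $H^0(C,L)^{n+1}$ with no base point, modulo $\F_q^\times$.

\subsection{Separating the local corrections}

For $v\notin S$, define $\alpha_v(y,\theta)$ to be $\omega_v(y,\theta)$ if $m_v(y)=0$, to be $1$ if $m_v(y)=1$, and to be $0$ otherwise. Put $\beta_v=\omega_v-\alpha_v$ for $v\notin S$, and $\beta_v=\omega_v$ for $v\in S$. By Lemma \ref{lem:local}(i), for $v\notin S$ we have $\beta_v=0$ when $m_v=0$, and $\beta_v=-1/(q_v+1)$ when $m_v=1$. Below, $\int$ denotes integration over primitive $y\in\OO_v^{n+1}$ together with summation over types. Thus $\int\alpha_v=\sigma_v$.

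We claim that, for some $\delta>0$,
\begin{equation}\label{eq:moment}
\sum_v\int|\beta_v|\,q_v^{\delta m_v}<\infty.
\end{equation}
For $v\notin S$, the region $m_v=1$ contributes $O(q_v^{\delta-2})$. For the other regions, Fubini's theorem reduces us to bounding the $\tau_v$-measure of the set of $x\in X(K_v)$ with $m_v(f(x))\ge m$. For $m\ge2$ this is $O(q_v^{-2})$, because the divisor $f^{-1}(\Delta)$ on the smooth model has geometrically reduced fibers. That divisor also has bounded multiplicities, so by Weierstrass preparation the measure is $O(q_v^{-m/b})$ for some fixed $b$. The second bound holds at the places of $S$ too. The claim follows on taking $\delta\le1/(4b)$.

Now expand
\[
\prod_v\omega_v=\sum_{T\supset S}\ \prod_{v\in T}\beta_v\prod_{v\notin T}\alpha_v.
\]
In a non-zero term, every multiple point of $D(y)$ lies in $T$. Write $T=T_1\sqcup T_2$, where $T_2$ consists of the places outside $S$ with $m_v=1$. The condition defining $\Sigma^\flat$ then involves only the $m_v$ with $v\in T_1$.

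Consider first the terms with $\deg T_2>\ep e$. For these, $\prod_{v\in T_2}|\beta_v|\le q^{-\ep e}$. For each $y$ there are $O(4^{de})$ choices of $T_2$ and of the types outside $T_1$. By Lemma \ref{lem:local}(iii), the factors at $T_1$ depend only on $y$ modulo a divisor of degree at most $2\ep e+O(1)$, and $y$ is equidistributed to such a modulus. By \eqref{eq:moment}, these terms therefore contribute
\[
\ll4^{de}q^{(n+1-\ep)e}\prod_v\left(1+\int|\beta_v|\right)\ll q^{(n+1-\delta)e}.
\]

\subsection{The main term}

In the remaining terms, fix $L$, $T$, and the multiplicities $(m_v)_{v\in T}$, and put $\mm=\sum_{v\in T}(m_v+n_v)v$. Then $\deg\mm\le4\ep e+O(1)\le e/(100d)$. Also fix the class $j$ of $y$ modulo $\mm$. We now have a congruence class in the sense of Notation \ref{nota:class}.

Choose a lift of $j$ to $\OO_v^{n+1}$ for each $v\in T$. The isomorphisms of Lemma \ref{lem:local}(iii) are power series in $\varpi$ whose coefficients are polynomial functions on $A$. So they trivialize the family of conics $X_y$, for $y\in A$, on the punctured formal disc at $v$. Using them, fix a type $\theta_v$ and a smooth model of that type for each $v\in T$. The factor $\prod_{v\in T}\beta_v$ is now constant.

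A point of $J$ gives a smooth conic bundle over $C$ as follows. Over $C\setminus T$, pull back the given model along $y$, and contract the unchosen component of each singular fiber. At each $v\in T$, glue in the fixed smooth model, using the theorem of Beauville and Laszlo \cite{BL}. This construction works in families over $J$.

The parity of a smooth conic bundle over $C_k$ is its class in $H^2(C_k,\mu_2)=\Z/2$, so it is locally constant in families. Changing one lift is an elementary modification at one geometric point, and this changes the parity. We therefore obtain a decomposition $J=J^+\sqcup J^-$ as in Proposition \ref{prop:count}.

By Lemma \ref{lem:local}(i), a point of $J(\F_q)$ is the same as a vector $y\in A(\F_q)$ with no base point, together with types $\theta_v$ for $v\notin T$ such that all $\alpha_v(y,\theta_v)=1$. Proposition \ref{prop:count} shows that the number of these with $|\theta|\equiv s$ is
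\[
q^{(n+1)(e+1-g-\deg\mm)}\left(\mathfrak S_T+O(q^{-\delta e})\right),
\]
whatever the parity of $s$.

We now sum over $j$, the types at $T$, the multiplicities, $T$, and $L$. By \eqref{eq:moment}, the errors add up to $O(q^{(n+1-\delta)e})$. At the same cost we may restore the terms with $\sum_{v\in T}m_v\deg v>\ep e$ that were left out. Since $\sigma_v+\int\beta_v=\int\omega_v$ for $v\notin S$, we get
\[
\Sigma^\flat=\frac{\#\Pic^0(C)}{q-1}\,q^{(n+1)(e+1-g)}\left(\prod_v\int\omega_v+O(q^{-\delta e})\right),
\]
and the product converges absolutely. By Fubini's theorem,
\[
\int\omega_v=\frac{1-q_v^{-1}}{1+q_v^{-1}}\,\tau_v(\Omega_v).
\]
Substituting into \eqref{eq:fibers} gives $N^\flat(e,h,\Omega)=\tau(\Omega)q^h+O(q^{h-\delta e})$.

\subsection{Smooth discriminant}

Suppose $\Delta$ is smooth. By Lemma \ref{lem:local}(iv), every $y$ satisfies $\sum_\theta\prod_v\omega_v(y,\theta_v)\ll2^{de}$. If $y$ is left out of $\Sigma^\flat$, then $2Z\le D(y)$ for some $Z$ of degree at least $\ep e/3$. Lemmas \ref{lem:squares} and \ref{lem:conic} therefore give
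\[
N(e,h,\Omega)-N^\flat(e,h,\Omega)\ll\gamma^eq^{h-\ep e/(3d)}+q^{h-e}\ll q^{h-\delta e}.
\]
Finally, for bounded $e$ both counts are $O(q^h)$ by Lemma \ref{lem:conic}. This proves Theorem \ref{thm:main}.

\section{Application to weak approximation}

It remains to deduce Corollary \ref{cor:wa}. The product defining $\tau(\Omega)$ converges absolutely, so $\tau(\Omega)>0$ whenever $\Omega$ is non-empty. For such an $\Omega$, Theorem \ref{thm:main} gives an $e_0$ such that
\begin{equation}\label{eq:lower}
N(e,h,\Omega)\ge N^\flat(e,h,\Omega)\ge\tfrac12\tau(\Omega)q^h\qquad\text{for }e_0\le e\le h/\kappa.
\end{equation}
The sets $\Omega$ form a basis for the topology of $\prod_vX(K_v)$, so (i) follows.

For (ii), choose $\Omega$ with one factor $\Omega_v$ contained in the given Zariski open set, and sum \eqref{eq:lower} over $e$.

For (iii), a morphism from a finite subscheme of $C$ to $X_0$ prescribes finitely many jets. The $\OO_v$-points with these jets form a set $\Omega$, which is non-empty because $X_0$ is smooth. Any point of $X(K)\cap\Omega$ is a morphism $C\to X_0$ extending the given one.

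\end{document}
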